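# Three singular points: the almost complex Montgomery–Yang problem, and Seifert spheres bounding Mazur manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** An almost complex 4-orbifold with isolated cyclic singularities, $b_2=1$, and $H_1=0$ on its smooth locus has at most three singular points. This solves the symplectic Montgomery–Yang problem for cyclic singularities. With no almost complex structure, we show that $n$ singular points force at least $n-2$ one-handles. In particular, no Seifert homology sphere with four or more singular fibres bounds a Mazur manifold.

## 1. Introduction

An *orbifold* $X$ will be a closed, connected, oriented, smooth 4-orbifold with isolated singular points. Let $M$ be the compact manifold obtained by removing cone neighbourhoods of these points. Let $h_1(X)$ be the least number of 1-handles in a handle decomposition of $M$ starting from the empty set. Handles of other indices are unrestricted.

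Call $X$ a *pseudofree plane* if its local groups are cyclic, $b_2(X)=1$ and $H_1(M;\mathbb Z)=0$. Each of the following gives a pseudofree plane with $n$ singular points (see §6):

1. $n$ disjoint rational homology balls in $\mathbb{CP}^2$ bounded by lens spaces other than $S^3$;
2. a pseudofree circle action on $S^5$, that is, a smooth action with no fixed points that is free outside $n$ exceptional orbits;
3. a homology ball bounded by a Seifert homology sphere with $n$ singular fibres.

In each case it is conjectured that $n\le3$. The first statement would follow from Kollár's smooth Bogomolov–Miyaoka–Yau (BMY) conjecture [Ko, Ow]. The second is the Montgomery–Yang problem [MY, FS2]. The third is the three fibres conjecture, which goes back to Fintushel and Stern [Ko, Conjecture 20].

### Previous results

- Lisca and Parma [LP1] constructed large families of triples of rational balls in $\mathbb{CP}^2$, and Golla and Owens [GO] found more. For the standard balls $B_{p,q}$, the bound $n\le3$ is known for algebraic degenerations [HP] and symplectic embeddings [ES].
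- For projective surfaces, Jo, Park and Park [JPP] proved $n\le3$ in 2026, completing work of Hwang and Keum. They use the orbifold BMY inequality, followed by a lattice analysis that combines Donaldson's theorem with the canonical spin$^c$ structure.
- No symplectic BMY inequality is known. Jo and Park [JP] ask whether a symplectic orbifold with $b_2=1$ and $\pi_1(M)=1$ has at most three singular points. They prove this when all singularities are rational double points.
- There are instanton obstructions to bounding Mazur manifolds [DLMS], and instanton lower bounds on numbers of handles [ADHLP]. To my knowledge, the three fibres conjecture was open even for Mazur manifolds.

### New results

**Theorem A.** *Let $X$ be an almost complex orbifold with $b_2(X)=1$.*

*(a) If $X$ is a pseudofree plane, it has at most three singular points.*

*(b) For arbitrary local groups, if $\pi_1(M)=1$, then $X$ has at most three singular points that are not of type $E_8$.*

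So the question of Jo and Park has a positive answer whenever there is no $E_8$ point. Part (a) also contains the cyclic case of the algebraic problem, which is the case settled in [JPP]. Its proof is short and uses neither the BMY inequality nor a case analysis.

**Theorem B.** *Every pseudofree plane has at most $h_1(X)+2$ singular points.*

**Corollary C.**

1. *If a Seifert homology sphere with $n\ge3$ singular fibres bounds a rational homology ball $W$, every handle decomposition of $W$ has at least $n-2$ one-handles. In particular, if $W$ is a Mazur manifold (contractible, with one handle of each index $0,1,2$), then $n=3$.*
2. *If $\mathbb{CP}^2$ is obtained by attaching handles to $n$ disjoint rational balls with lens space boundaries, at least $n-2$ three-handles are used. Also, at most three balls $B_{p,q}$ with $p\ge2$ have disjoint almost complex embeddings in $\mathbb{CP}^2$, in the sense of [LP2].*
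3. *A pseudofree circle action on an integral homology 5-sphere has at most three exceptional orbits if it is a Reeb flow, or if it preserves a metric of positive Ricci curvature.*

The triples of [LP1], and those in the main theorem of [GO], are completed to $\mathbb{CP}^2$ using a single 3-handle. By part 2, no construction with that property can produce four balls.

The proofs compare the indices $I^\pm(L)$ of the two halves of the de Rham operator twisted by a line bundle $L$. For the generating line bundle of a pseudofree plane,
$$I^+(L)+I^-(L)=n-3 .$$
Fintushel and Stern [FS1] proved that $I^-(L)\le0$. The new point is to bound $I^+(L)$. In the almost complex case, Seiberg–Witten theory does this. In general we prove the following Morse inequality.

**Theorem D.** *If $b_1(X)=b^-(X)=0$, every orbifold line bundle $L$ satisfies*
$$I^+(L)\le h_1(X)-1 .$$

The unrestricted smooth conjectures are not proved here, nor is the symplectic statement in the presence of $E_8$ points.

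## 2. Two indices

Let $L$ be a Hermitian orbifold line bundle with unitary connection $A$. Define $I^\pm(L)$ to be the complex index of
$$d_A^*\oplus d_A^\pm:\Omega^1(L)\longrightarrow\Omega^0(L)\oplus\Omega^\pm(L).$$
These indices satisfy excision. For flat $L$ they equal $b_1(X;L)-b_0(X;L)-b^\pm(X;L)$.

Let $m(L)$ be the number of singular points at which the local group acts nontrivially on $L$. Let $e(X)$ be the Euler characteristic of the underlying space.

**Lemma 2.1.** $I^+(L)+I^-(L)=m(L)-e(X)$.

*Proof.* The direct sum of the two operators has the symbol of $d_A+d_A^*:\Omega^{\rm odd}(L)\to\Omega^{\rm even}(L)$. By Kawasaki's index theorem [Ka], minus its index equals
$$\int_X(\text{Euler form})+\sum_i\frac1{|\Gamma_i|}\sum_{1\ne\gamma\in\Gamma_i}\rho_i(\gamma),$$
where $\rho_i$ is the character of the local group $\Gamma_i$ on $L$. For trivial $L$ this is $e(X)$. Each nontrivial $\rho_i$ lowers it by one. ∎

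**Lemma 2.2.** *Suppose $b_2(X)=b^+(X)=1$ and $H_1(M)=0$. Put $a_i=|\Gamma_i^{\rm ab}|$ and $\alpha=\prod a_i$. Then the $a_i$ are pairwise coprime, and the group of orbifold line bundles is infinite cyclic. A generator $L_0$ has $c_1(L_0)^2=1/\alpha$, and its character at the $i$-th point has order $a_i$.*

*Proof.* Orbifold line bundles are classified by $H^2(M)\cong\mathbb Z$. Since $H^3(M,\partial M)=H_1(M)=0$, there is an exact sequence
$$0\to H^2(M,\partial M)\to H^2(M)\to\bigoplus_i\operatorname{Hom}(\Gamma_i,S^1)\to0 .$$
So the last group is cyclic of order $\alpha$, generated by $L_0$, and $\alpha c_1(L_0)$ generates $H^2(M,\partial M)$. Poincaré duality gives $\alpha c_1(L_0)^2=1$. ∎

In this situation, let $\mathcal M$ be the moduli space of self-dual connections on the orbifold $SO(3)$-bundle $L_0\oplus\mathbb R$, which has $p_1=1/\alpha$. By Uhlenbeck compactness for orbifolds, a divergent sequence in $\mathcal M$ bubbles at some point. If the local group there is $\Gamma$ (possibly trivial), and charge $j\ge1$ is lost in the uniformizing chart, then $p_1$ drops by $4j/|\Gamma|$. Hence
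$$\frac{4j}{|\Gamma|}\le\frac1\alpha. \tag{2.1}$$

**Proposition 2.3** (Fintushel–Stern [FS1]). *If $\mathcal M$ is compact, then $I^-(L_0)\le0$. In particular, this holds for pseudofree planes.*

*Proof.* We recall the argument. There are no flat connections, because $p_1\ne0$. Since $H^1(M;\mathbb Z/2)=0$, every reducible connection preserves a splitting $L\oplus\mathbb R$. Then $c_1(L)^2=1/\alpha$, so $L=L_0^{\pm1}$. As $b_1=b^-=0$, there is exactly one reducible point.

Suppose $I=I^-(L_0)>0$. After perturbation, a neighbourhood of this point is a cone on $\mathbb{CP}^{I-1}$, and its complement is a compact manifold with that boundary. The base-point $SO(3)$-bundle extends over this manifold. But its class $w_2^{I-1}$ evaluates nontrivially on $\mathbb{CP}^{I-1}$, a contradiction.

For cyclic local groups we have $|\Gamma|\le\alpha$, so (2.1) is impossible and $\mathcal M$ is compact. ∎

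We also need a standard form of the Borsuk–Ulam theorem.

**Lemma 2.4.** *Let $\mathcal D:H\to H'$ be a Fredholm operator of positive index between Hilbert spaces. Let $K:H\to H'$ be continuous and odd, taking bounded sets to relatively compact sets. Then $\mathcal D+K$ has a zero on the boundary of every bounded symmetric open neighbourhood of $0$.*

*Proof.* After moving a finite-rank operator from $K$ to $\mathcal D$, we may assume that $\mathcal D$ is onto. Use $\mathcal D$ to identify $H'$ with $(\ker\mathcal D)^\perp\subsetneq H$. Our map is now an odd compact perturbation of the identity, with values in a proper closed subspace. If it had no zero on the boundary, its Leray–Schauder degree would be odd [De, §8]. Its image would then contain a neighbourhood of $0$. ∎

## 3. Almost complex orbifolds

The next lemma is the orbifold version of the Seiberg–Witten proof of Donaldson's theorem; compare [FF, BF].

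**Lemma 3.1.** *If $b_1(X)=b^-(X)=0$, every orbifold spin$^c$ Dirac operator on $X$ has nonnegative index.*

*Proof.* Otherwise reverse the orientation, so that $b^+=0$ and the index is positive. For each positive spinor $\psi$, the curvature equation $F_A^+=q(\psi)$ has a unique solution $A(\psi)$ in a fixed Coulomb slice, and $A(-\psi)=A(\psi)$.

The map $\psi\mapsto D_{A(\psi)}\psi$ from $W^{3,2}$ to $W^{2,2}$ satisfies the hypotheses of Lemma 2.4. It therefore has zeros of arbitrarily large norm. This contradicts the usual a priori bound for the Seiberg–Witten equations. ∎

**Proposition 3.2.** *If $X$ is almost complex with $b_1=0$ and $b_2=1$, then $b^+=1$, and $I^+(L)\le0$ for every $L$.*

*Proof.* Let $\chi(L)$ be the index of the canonical spin$^c$ Dirac operator twisted by $L$. Its symbol is that of
$$\bar\partial+\bar\partial^*:\Omega^{0,0}(L)\oplus\Omega^{0,2}(L)\to\Omega^{0,1}(L).$$
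For a Hermitian metric we have
$$\Lambda^1_{\mathbb C}=\Lambda^{0,1}\oplus\Lambda^{1,0},\qquad 
\Lambda^0_{\mathbb C}\oplus\Lambda^+_{\mathbb C}\cong(\Lambda^{0,0}\oplus\Lambda^{0,2})\oplus(\Lambda^{0,0}\oplus\Lambda^{2,0}).$$
Under these identifications, $d_A^*\oplus d_A^+$ has the symbol of $(\bar\partial^*+\bar\partial)\oplus(\partial^*+\partial)$. The first summand has index $-\chi(L)$. The second is the complex conjugate of the first summand for $L^{-1}$. Thus
$$I^+(L)=-\chi(L)-\chi(L^{-1}).$$
For trivial $L$, this shows that $1+b^+$ is even. So $b^+=1$ and $b^-=0$, and Lemma 3.1 applies to both terms. ∎

### Proof of Theorem A(a)

We have $e(X)=3$ and $m(L_0)=n$. Lemma 2.1 and Propositions 2.3 and 3.2 give
$$n-3=I^+(L_0)+I^-(L_0)\le0. \qquad\blacksquare$$

### Proof of Theorem A(b)

We use the classification of finite subgroups $\Gamma\subset U(2)$ acting freely on $S^3$. Write $a=|\Gamma^{\rm ab}|$. There are three possibilities.

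- $\Gamma$ is cyclic, tetrahedral or octahedral, and $|\Gamma|\le24a$.
- $\Gamma$ is icosahedral, with $|\Gamma|=120a$ and $\gcd(a,30)=1$.
- $\Gamma$ is dihedral. Its link then Seifert fibres over $\mathbb{RP}^2$ with at most one singular fibre, of order $s\ge1$, and $a=4s$.

The only singular point with $a=1$ is $E_8$. Suppose that at least four points have $a>1$. By coprimality, at most one is dihedral.

**Removing a dihedral point.** If there is none, put $X'=X$ and $L'=L_0$. Then $I^-(L')>0$ by Lemma 2.1 and Proposition 3.2.

Otherwise, let $V$ be the mapping cylinder of the Seifert fibration over $\mathbb{RP}^2$. It is a rationally acyclic orbifold with at most one singular point, cyclic of order $s$. Its orbifold fundamental group $\mathbb Z/2s$ is a quotient of $\Gamma$.

Replace the dihedral cone by $V$, obtaining $X'$. The smooth locus is still simply connected, and $\alpha'=\alpha/4$. Comparing squares shows that a generator $L'$ on $X'$ restricts to $L_0^{2}$ on $M$. On $V$ it is flat, with a character $\rho$ of order $2s$.

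The link and its cone are acyclic with coefficients in $\rho$. Also, $H^*(V;\rho)$ is the $\rho$-isotypic part of $H^*(S^2)$. Excision therefore gives
$$I^-(X,L_0^2)=I^-(X',L')+b^-(V;\rho).$$
The last term is zero. For $s>1$, the group $H^2(V;\rho)$ vanishes. For $s=1$, the group $\Gamma$ is binary dihedral in $SU(2)$, of order $4r\ge8$. The double cover of $V$ is then a disc bundle over $S^2$ whose oriented boundary is the link of $A_{2r-1}$, so its Euler number is $+2r$.

All the other $a_i$ are odd, so $m(L_0^2)\ge4$. Lemma 2.1 and Proposition 3.2 again give $I^-(L')>0$.

**Compactness.** By Proposition 2.3, it now suffices to exclude bubbling on $X'$. At a bubble point put $q=\alpha'/a$. By coprimality, either $q\ge30$, or a dihedral point was removed, $a>1$, and $q\in\{15,21\}$. So (2.1) forces the bubble point to be icosahedral, with $jq\le30$.

If $jq=30$, all the energy is lost at this point. The limit is flat, hence trivial by simple connectivity. But its isotropy at the other singular points is unchanged, and some of it is nontrivial. This is a contradiction.

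Otherwise $j=1$, $a>1$ and $q\in\{15,21\}$. The bubble is the standard instanton on $\Lambda^+S^4$. Its isotropy at infinity is the action of $\Gamma$ on $\Lambda^-\mathbb C^2$, which factors through the icosahedral rotation group. Removing this bubble leaves an orbifold bundle with
$$p_1=\frac1{aq}-\frac1{30a},$$
all of whose isotropy representations factor through groups of order prime to $a$.

Modulo $\mathbb Z$, the number $p_1$ is a sum of Chern–Simons invariants of these representations, and each is killed by the order of the corresponding group. Hence $a$ divides $30-q\in\{15,9\}$. This contradicts $a>1$ and $\gcd(a,30)=1$. ∎

## 4. A nonlinear equation

In this section and the next, $b_1(X)=b^-(X)=0$ and $L$ is any orbifold line bundle. Fix a metric $g$ and a smooth function $f$. Put $w=e^{-f}$ and $\operatorname{Ric}_f=\operatorname{Ric}+\operatorname{Hess}f$.

For a unitary connection $A$ and $\phi\in\Omega^1(L)$, define real 2-forms
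$$F=iF_A,\qquad \omega=i\phi\wedge\bar\phi,\qquad G=F+\omega ,$$
and put $\Theta=d_A\phi$. We study the equations
$$\Theta^+=0,\qquad d_A^*(w\phi)=0,\qquad G^-=0. \tag{4.1}$$
Up to orientation, these are a reduction of the Kapustin–Witten equations [KW] for the metric $wg$. In general, solutions of those equations can diverge through growth of $\phi$ [Ta]. We will control this growth by choosing $g$ and $f$.

**Energy identity.** By Stokes' theorem, $\int F\wedge\omega=\int\Theta\wedge\bar\Theta=-\int|\Theta|^2$. Since $\omega\wedge\omega=0$, expanding $\int G\wedge G$ gives
$$\int\big(|G|^2+2|\Theta|^2\big)=E,\qquad E:=4\pi^2c_1(L)^2. \tag{4.2}$$
The right side is independent of $g$, $f$ and the solution.

**Bochner identity.** In an orthonormal frame, the middle equation of (4.1) reads $\sum_\mu(\nabla_\mu-f_\mu)\phi_\mu=0$. Differentiating it and commuting derivatives gives
$$-\sum_\mu(\nabla_\mu-f_\mu)(\nabla_\mu\phi_\nu-\Theta_{\mu\nu})+\sum_\mu(\operatorname{Ric}_f)_{\mu\nu}\phi_\mu-i\sum_\mu F_{\mu\nu}\phi_\mu=0. \tag{4.3}$$
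For each pair $\mu,\nu$ separately,
$$\operatorname{Re}(-iF_{\mu\nu}\phi_\mu\bar\phi_\nu)=-\tfrac12F_{\mu\nu}\omega_{\mu\nu}=\tfrac14\big(F_{\mu\nu}^2+\omega_{\mu\nu}^2-G_{\mu\nu}^2\big). \tag{4.4}$$
Define $Q(\psi)=\int w\big(|\nabla\psi|^2+\operatorname{Ric}_f(\psi,\bar\psi)\big)$. Pairing (4.3) with $w\phi$ and integrating gives
$$Q(\phi)\le\int w\big(|\Theta|^2+\tfrac12|G|^2\big)\le E\sup w. \tag{4.5}$$

**Stress–energy identity.** Let $Z$ be a real Lipschitz vector field. Integrating the divergence of $w\big(\operatorname{Re}(\overline{\phi(Z)}\,\phi^\sharp)-\frac12|\phi|^2Z\big)$ gives
$$\int w\Big(\operatorname{Re}\sum\nabla_\mu Z_\nu\,\phi_\mu\bar\phi_\nu-\tfrac12(\operatorname{div}Z-Zf)|\phi|^2\Big)=-\int w\operatorname{Re}\sum\bar\Theta_{\mu\nu}\phi_\mu Z_\nu. \tag{4.6}$$

**Fredholm formulation.** Since $b_1=b^-=0$, the operator $d^-$ is an isomorphism from coclosed 1-forms to anti-self-dual 2-forms. Fix $A_0$ with self-dual curvature. For $\phi\in H:=W^{3,2}(T^*X\otimes L)$, set $A(\phi)=A_0-ia$, where $d^*a=0$ and $d^-a=-\omega^-$. Then $A(\phi)$ is even in $\phi$ and solves $G^-=0$.

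The map
$$\Psi(\phi)=\big(w^{-1}d^*_{A(\phi)}(w\phi),\ d^+_{A(\phi)}\phi\big)\in W^{2,2}$$
is the sum of a linear operator of real index $2I^+(L)$ and a compact cubic map. Its zeros are smooth solutions of (4.1).

**Lemma 4.1.** *For fixed $g$ and $f$, a set of zeros of $\Psi$ that is bounded in $L^2$ is bounded in $H$.*

*Proof.* In the metric $wg$, equations (4.1) hold with weight $1$. The Weitzenböck formula for $2d_A^*d_A^++d_Ad_A^*$ in that metric gives
$$0=\operatorname{Re}\langle\nabla^*\nabla\phi,\phi\rangle+\operatorname{Ric}(\phi,\bar\phi)-2\langle F^-,\omega\rangle .$$
The last term equals $2|\omega^-|^2\ge0$. Hence $d^*d|\phi|^2\le C|\phi|^2$, and the mean value inequality bounds $\sup|\phi|$. Then $a$ is bounded in $W^{1,p}$ for every finite $p$, and elliptic bootstrapping finishes the proof. ∎

**Proposition 4.2.** *If $\operatorname{Ric}_f>0$ for some $g$ and $f$, then $I^+(L)\le0$.*

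*Proof.* By (4.5) and Lemma 4.1, the zeros of $\Psi$ are bounded. Apply Lemma 2.4. ∎

## 5. Proof of Theorem D

It suffices to prove the weaker inequality
$$I^+(L)\le h_1(X) \tag{5.1}$$
for all $X$ and $L$. Indeed, excision gives $I^+(L\#L)=2I^+(L)+1$ on $X\#X$. Also $h_1(X\#X)\le2h_1(X)$, because $M\#M$ is obtained from a boundary connected sum by attaching a 3-handle. So (5.1) gives $2I^+(L)+1\le2h_1(X)$, which is Theorem D.

To prove (5.1), we take $f$ to be a steep Morse function, following Witten [Wi]. This concentrates solutions on the 1-handles. We then stretch the 1-handles, so that a large solution becomes nearly parallel at the centre of one of them. One extra complex equation per 1-handle excludes such solutions.

### Step 0. The metric and the weight

Let $k=h_1(X)$. Choose a Morse function $\tau$ on $X$ whose local maxima include the singular points. Arrange that its minima have negative values, that it has $k$ critical points of index one, all at level $0$, and that its other critical values are positive.

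Multiply $\tau$ by a large constant. Its positive critical values then exceed $5$, and the index-one points have large disjoint Morse charts $(t,y)\in\mathbb R\times\mathbb R^3$ in which $\tau=\frac12(|y|^2-t^2)$.

Flatten $-t^2/2$ near $t=0$, cutting off this small change in $5\le|y|\le6$, and add a small constant. On disjoint boxes $R_j=\{|t|\le3,\ |y|\le5\}$, for $1\le j\le k$, we now have
$$\tau=\gamma(t)+\tfrac12|y|^2 .$$
Here $\gamma$ is even, concave, uniformly close to $-t^2/2$, and zero exactly on a short interval $[-\delta,\delta]$. The index-one points have become critical segments $[-\delta,\delta]\times\{0\}$. The other critical points are unchanged.

Fix a metric that is Euclidean on the $R_j$ and on Morse charts about the other critical points. For $\Lambda\ge2$, stretch it in the $t$-direction on $\{|t|<\delta,\ |y|\le3\}$ so that each segment has length $2\Lambda$. Interpolate back to the original metric in $3\le|y|\le4$. Call the result $g$.

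Let $x$ be the arclength coordinate replacing $t$. Then $R_j\cap\{\tau\le4\}$ is Euclidean in the coordinates $(x,y)$. On it, $x\,\partial_x\tau\le0$, and $\tau=\frac12|y|^2$ when $|x|\le\Lambda$. We write $\phi_x$ and $\phi_y$ for the components of $\phi$ there. On $\{\tau\le4\}$, the curvature and $\operatorname{Hess}\tau$ are bounded independently of $\Lambda$.

For constants $S\ge T>4$, let $f=\kappa(\tau)$, where
$$\kappa(s)=Ts\ \ (s\le1),\qquad \kappa'(s)=S\ \ (s\ge2),\qquad 0\le\kappa''\le\tfrac14(\kappa')^2 .$$
Such a $\kappa$ exists for every $S$, because the last condition says $-\frac14\le(1/\kappa')'\le0$. Note that $\sup w$ depends only on $T$.

From now on $\|\psi\|^2=\int w|\psi|^2$, and $\phi$ is a zero of $\Psi$.

### Step 1. Localization on the 1-handles

Fix smooth functions with $\sum\eta_\lambda^2=1$, as follows. There is one for each component of the critical set, equal to $1$ near that component, and these have small disjoint supports. There is one further function, supported away from the critical set.

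The function $\eta_j$ for the $j$-th segment is supported in $\{|t|\le1,\ |y|\le1\}$, and depends only on $y$ when $|t|\le\delta$. Thus $C_0=\sup\sum|d\eta_\lambda|^2$ is independent of $\Lambda$, $S$ and $T$, and
$$\sum_\lambda Q(\eta_\lambda\phi)\le Q(\phi)+C_0\|\phi\|^2 .$$

For any vector field $Y$, expanding $\int w|\nabla\psi+Y^\flat\otimes\psi|^2\ge0$ gives
$$\int w|\nabla\psi|^2\ge\int w\big(\operatorname{div}Y-Yf-|Y|^2\big)|\psi|^2 .$$
We use this to bound $Q(\psi)$ for each $\psi=\eta_\lambda\phi$.

- *At a minimum,* $\operatorname{Ric}_f=Tg$, so $Q(\psi)\ge T\|\psi\|^2$.
- *At a point of index $p\ge2$,* we have $f=\text{const}+\frac S2(|z_+|^2-|z_-|^2)$. Taking $Y=Sz_-\cdot\partial_{z_-}$ gives $Q(\psi)\ge(p-1)S\|\psi\|^2$.
- *At a segment,* take $Y=-f_x\partial_x$. Since $f_{xx}\le0$,
$$Q(\psi)\ge\int w\big(-f_{xx}|\psi|^2+f_{xx}|\psi_x|^2+T|\psi_y|^2\big)\ge T\|\psi_y\|^2 .$$
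- *Away from the critical set,* take $Y=-\frac12\nabla f$. The bounds on $\kappa''$ give
$$Q(\psi)\ge\int w\Big(\tfrac18(\kappa')^2|d\tau|^2-2\kappa'|\operatorname{Hess}\tau|-|\operatorname{Ric}|\Big)|\psi|^2 .$$
On $\{\tau\le4\}$, the bracket is at least $\kappa'$ once $T$ is large, independently of $\Lambda$. On $\{\tau\ge4\}$, the same holds once $S$ is large in terms of $\Lambda$.

Fix such a $T$, with $T\ge\max(12,8C_0)$. For each $\Lambda$, fix such an $S$, with $S\ge\Lambda^3$. Below, $C$ denotes constants independent of $\Lambda$ and $\phi$.

Put $|\phi|_\perp^2=|\phi|^2-\sum_j\eta_j^2|\phi_x|^2$. Summing the four estimates and using (4.5) gives
$$\int w\,\kappa'(\tau)|\phi|_\perp^2\le C+C_0\|\phi\|^2 .$$
In particular,
$$\int w|\phi|^2_\perp\le C+\tfrac18\|\phi\|^2,\qquad \int_{\tau\ge2}w|\phi|^2\le C\Lambda^{-3}\big(1+\|\phi\|^2\big). \tag{5.2}$$

### Step 2. The centres control the whole solution

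Define
$$P_j=\{|x|\le1,\ |y|\le2\}\subset R_j,\qquad N(\phi)^2=\sum_j\int_{P_j}w|\phi_x|^2 .$$
We claim that, for large $\Lambda$,
$$\|\phi\|^2\le C\big(\Lambda N(\phi)^2+\Lambda^2\big). \tag{5.3}$$

Let $\beta$ be a fixed cutoff function of $\tau$, equal to $1$ for $\tau\le2$ and to $0$ for $\tau\ge3$. Let $\xi(x)$ be the odd function equal to $-(\Lambda+1)x$ on $[0,1]$, to $x-\Lambda-2$ on $[1,\Lambda+2]$, and to $0$ beyond.

Apply (4.6) with $Z=\zeta\partial_x$ on each $R_j$, where $\zeta=\xi\beta$. The integrand on the left is $w$ times
$$\tfrac12\zeta_x\big(|\phi_x|^2-|\phi_y|^2\big)+\operatorname{Re}\big((\nabla_y\zeta\cdot\phi_y)\bar\phi_x\big)+\tfrac12\zeta f_x|\phi|^2 .$$
The last term is nonnegative. On $\{\tau\le2\}$ we have $\zeta=\xi$. On $\{\tau\ge2\}$ the first two terms are bounded in absolute value by $C\Lambda|\phi|^2$. By (4.2), the right side of (4.6) is at most $C\Lambda\|\phi\|$.

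With $U_j=R_j\cap\{1\le|x|\le\Lambda+2,\ \tau\le2\}$, we obtain
$$\sum_j\int_{U_j}w|\phi_x|^2\le\sum_j\int_{U_j}w|\phi_y|^2+(\Lambda+1)N^2+C\Lambda\int_{\tau\ge2}w|\phi|^2+C\Lambda\|\phi\| .$$
Now $|\phi_y|\le|\phi|_\perp$ and $\operatorname{supp}\eta_j\subset U_j\cup P_j$. Therefore
$$\|\phi\|^2\le2\int w|\phi|_\perp^2+(\Lambda+2)N^2+C\Lambda\int_{\tau\ge2}w|\phi|^2+C\Lambda\|\phi\| .$$
Together with (5.2), this proves (5.3).

### Step 3. Uniform bounds at the centres

Let $D_j\subset P_j$ be the Euclidean unit ball. We claim that $N(\phi)\le\Lambda$ implies
$$\int_{D_j}\big(|\nabla\phi_x|^2+|F|^2\big)\le C,\qquad N(\phi)^2\le C+C\sum_j\int_{D_j}|\phi_x|^2. \tag{5.4}$$

By (5.3) and (5.2), we have $\|\phi\|^2\le C\Lambda^3$ and $\int_{\tau\ge2}w|\phi|^2\le C$.

On the tube $\{|x|\le\Lambda,\ \tau\le3\}\subset R_j$, the metric is flat and $w\le1$. Moreover, $f$ depends only on $y$, and its Hessian in $y$ is at least $T$. Put $\eta=(e^{-|x|}-e^{-\Lambda})_+\,\beta$.

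Multiply (4.3) by $w\eta^2\bar\phi_\nu$, sum over the three $y$-indices $\nu$ only, and integrate the real part. Every unordered pair of distinct indices occurs once or twice in the curvature term. By (4.4), that term is at least $\frac14|F|^2-\frac12|G|^2$. Integration by parts and the Cauchy–Schwarz inequality give
$$\int w\eta^2\Big(\tfrac12|\nabla\phi_y|^2+T|\phi_y|^2+\tfrac14|F|^2\Big)\le\int w\eta^2\big(4|\Theta|^2+\tfrac12|G|^2\big)+5\int w|d\eta|^2|\phi_y|^2 .$$

The first integral on the right is at most $2E$. For the second, use
$$|d\eta|^2\le2\eta^2+2e^{-2\Lambda}+C\,\mathbf 1_{\{\tau\ge2\}} .$$
The contribution of $2\eta^2$ is absorbed on the left, since $T\ge12$. The other two contributions are bounded by $C$. As $\eta$ is bounded below on $P_j$,
$$\int_{P_j}w\big(|\nabla\phi_y|^2+|\phi_y|^2+|F|^2\big)\le C .$$

The derivatives $\nabla_y\phi_x$ differ from $\nabla_x\phi_y$ by components of $\Theta$. Hence $\int_{P_j}w|\nabla_y\phi_x|^2\le C$.

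On $P_j'=\{|x|\le1,\ |y|\le1\}$ we have $w\ge e^{-T/2}$ and $|df|\le T$. The equation $d_A^*(w\phi)=0$ expresses $\nabla_x\phi_x$ in terms of $\phi_y$ and $\nabla\phi_y$. So $\int_{P_j'}|\nabla\phi_x|^2\le C$, and the first half of (5.4) follows.

For the second half, put $u=|\phi_x|$. Since $w$ is a nonincreasing function of $|y|$, integration along rays in $y$ gives
$$\int_{P_j}wu^2\le C\int_{P_j'}u^2+C\int_{P_j}w|d_yu|^2 .$$
The Poincaré inequality gives $\int_{P_j'}u^2\le C\int_{D_j}u^2+C\int_{P_j'}|du|^2$. Both gradient terms are bounded, by Kato's inequality. This proves (5.4).

### Step 4. One extra equation per 1-handle

Fix a unitary trivialization of $L$ over $D_j$. Given $\phi\in H$, there is a unique real function $\sigma$ of mean zero such that, after changing the trivialization by $e^{i\sigma}$, the connection $A(\phi)$ becomes $d+i\mathsf a$ with $\mathsf a$ orthogonal in $L^2(D_j)$ to all exact forms. This is the Coulomb gauge with Neumann boundary condition, so
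$$\|\mathsf a\|_{W^{1,2}(D_j)}\le C\|F\|_{L^2(D_j)} .$$

In this trivialization, define $\ell_j(\phi)=\int_{D_j}\phi_x\in\mathbb C$. The function $\ell_j$ is continuous and bounded on bounded sets. It is odd because $A(\phi)$ is even.

Suppose that $I^+(L)>k$. Then $(\Psi,\ell_1,\dots,\ell_k)$ satisfies the hypotheses of Lemma 2.4, with real index $2I^+(L)-2k>0$.

Fix a large $\Lambda$. By (5.3) and Lemma 4.1, there is an $r$ such that every zero of $\Psi$ with $N\le\Lambda$ has $H$-norm less than $r$. Apply Lemma 2.4 to the set $\{N<\Lambda,\ \|\phi\|_H<r\}$. We obtain a solution with
$$N(\phi)=\Lambda,\qquad \ell_1(\phi)=\dots=\ell_k(\phi)=0 .$$
If $k=0$, this is already absurd.

Otherwise let $\Lambda\to\infty$. By (5.4), along a subsequence there is a fixed $j$ with $\|\phi_x\|_{L^2(D_j)}\to\infty$. In the Coulomb trivialization, put $\psi=\phi_x/\|\phi_x\|_{L^2(D_j)}$. On the unit ball we then have
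$$\|\psi\|_{L^2}=1,\qquad\int\psi=0,\qquad\|d\psi+i\mathsf a\psi\|_{L^2}\to0,\qquad\|\mathsf a\|_{W^{1,2}}\le C .$$

By Kato's inequality, $|\psi|$ converges in $W^{1,2}$ to a positive constant. So $\psi$ is bounded in $L^4$, hence $\mathsf a\psi$ is bounded in $L^2$, and $\psi$ is bounded in $W^{1,2}$.

Pass to weak $W^{1,2}$ limits. They satisfy $d\psi+i\mathsf a\psi=0$ and $\int\psi=0$, and $|\psi|$ is a positive constant. Applying $d$ gives $\psi\,d\mathsf a=0$, so $\mathsf a$ is closed and therefore exact. It is also orthogonal to all exact forms, so $\mathsf a=0$. Thus $\psi$ is a nonzero constant with integral zero.

This contradiction proves (5.1), and with it Theorem D. ∎

## 6. Applications

**Proof of Theorem B.** Orient $X$ so that $b^+=1$. By Lemma 2.1, Proposition 2.3 and Theorem D,
$$n-3=I^+(L_0)+I^-(L_0)\le h_1(X)-1. \qquad\blacksquare$$

**Proof of Corollary C(1).** Glue to $W$ the mapping cylinder of the Seifert fibration $\partial W\to S^2$. This gives an orbifold $X$ with $b_1=0$, $b_2=1$ and $n$ cyclic singular points. Orient it so that $b^+=1$.

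Choose a Morse function on $S^2$ with one minimum, $n-1$ saddles, and maxima at the cone points. It shows that $M$ is obtained from $W$ by attaching one 2-handle and $n-1$ three-handles. So $h_1(X)$ is at most the number of 1-handles of $W$. If $W$ is an integral homology ball, then $X$ is a pseudofree plane and Theorem B applies.

In general, let $L$ be the line bundle of the Seifert fibration, pulled back to the mapping cylinder and extended trivially over $W$. Then $m(L)=n$, and the Fintushel–Stern invariant [FS1] is $R(\partial W)=2I^-(L)-1$.

Neumann and Zagier [NZ] showed that $R=2c-3$, where $c$ is the absolute value of the central weight of the standard definite plumbing. Issa and McCoy [IM] showed that $c=1$ if the Seifert sphere bounds a rational homology ball. Hence $I^-(L)=0$ and $I^+(L)=n-3$. Theorem D completes the proof. ∎

**Proof of Corollary C(2).** Let $M$ be the complement of the balls $B_i$. We recall why $H_1(M)=0$; compare [Ow]. By duality, $H_1(M)$ is the cokernel of
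$$H^2(\mathbb{CP}^2)\to\bigoplus H^2(B_i).$$

For a single ball $B$, Mayer–Vietoris shows that $H_1(B)\oplus H_1(M)$ is cyclic. Since $H_1(M)$ is a quotient of the finite group $H^2(B)\cong H_1(B)$, it vanishes. Thus each individual restriction map is onto.

If a prime $p$ divided the orders of two of the groups $H^2(B_i)$, two disjoint balls would both carry the generator of $H_2(\mathbb{CP}^2;\mathbb Z/p)$. This class has nonzero square, so that is impossible. The orders are therefore pairwise coprime, and $H_1(M)=0$.

Coning off $\partial M$ gives a pseudofree plane. Turned upside down, the attached handles form a handle decomposition of $M$, whose 1-handles are the original 3-handles. Apply Theorem B.

For the last assertion, recall that $B_{p,q}$ is the Milnor fibre of a cyclic quotient singularity. Its almost complex structure near the boundary therefore extends, up to homotopy, over the orbifold cone. So the pseudofree plane is almost complex, and Theorem A applies. ∎

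**Proof of Corollary C(3).** The orbit space $X$ has $b_2=1$, by the rational Gysin sequence. The exceptional orbits have codimension four, so their complement has $H_1=0$. This complement is a circle bundle over the smooth locus of $X$, so $H_1(M)=0$. Thus $X$ is a pseudofree plane.

For a Reeb flow, the differential of the contact form descends to a symplectic form on $X$. Theorem A applies.

For an invariant metric of positive Ricci curvature, give $X$ the quotient metric. Let $e^{-f}$ be the length of the generating Killing field, and let $\Omega$ be the curvature of the circle bundle. The Ricci curvature of the 5-manifold on the horizontal lift of a vector $v$ is
$$\operatorname{Ric}_f(v,v)-df(v)^2-\tfrac12e^{-2f}|\iota_v\Omega|^2 .$$
Hence $\operatorname{Ric}_f>0$. Lemma 2.1 and Propositions 2.3 and 4.2 give $n\le3$. ∎

**Sharpness.** Weighted projective planes show that the bound in Theorem A is sharp.

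The sphere $\Sigma(2,3,13)$ bounds a Mazur manifold [AK]. The resulting pseudofree plane has $n=3$ and $h_1\le1$, so our inequalities force $I^+(L_0)=0$. The connected sum of $k$ copies has $h_1\le k$ and carries a line bundle with $I^+=k-1$. So Theorem D is sharp for every $k\ge1$.

These connected sums have simply connected smooth locus. The inequality $I^+(L_0)\le0$ for all pseudofree planes would imply all three conjectures in §1, but it cannot follow from definiteness and simple connectivity alone.

## References

- [ADHLP] P. Aceto, A. Daemi, J. Hom, T. Lidman, J. Park, *Handle decomposition complexity and representation spaces*, arXiv:2210.06607.
- [AK] S. Akbulut, R. Kirby, *Mazur manifolds*, Michigan Math. J. 26 (1979).
- [BF] S. Bauer, M. Furuta, *A stable cohomotopy refinement of Seiberg–Witten invariants: I*, Invent. Math. 155 (2004).
- [De] K. Deimling, *Nonlinear Functional Analysis*, Springer, 1985.
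- [DLMS] A. Daemi, T. Lidman, M. Miller Eismeier, N. Saveliev, *Mazur manifolds and instanton Floer homology*, arXiv:2611.36506.
- [ES] J. Evans, I. Smith, *Markov numbers and Lagrangian cell complexes in the complex projective plane*, Geom. Topol. 22 (2018).
- [FF] Y. Fukumoto, M. Furuta, *Homology 3-spheres bounding acyclic 4-manifolds*, Math. Res. Lett. 7 (2000).
- [FS1] R. Fintushel, R. Stern, *Pseudofree orbifolds*, Ann. of Math. 122 (1985).
- [FS2] R. Fintushel, R. Stern, *O(2) actions on the 5-sphere*, Invent. Math. 87 (1987).
- [GO] M. Golla, B. Owens, *The Farey tree and embeddings of lens spaces and rational balls in $\mathbb{CP}^2$*, arXiv:2512.09183.
- [HP] P. Hacking, Y. Prokhorov, *Smoothable del Pezzo surfaces with quotient singularities*, Compos. Math. 146 (2010).
- [IM] A. Issa, D. McCoy, *On Seifert fibered spaces bounding definite manifolds*, arXiv:1807.10310.
- [JP] W. Jo, J. Park, *Symplectic $\mathbb Q$-homology projective planes with rational double points*, arXiv:2611.36352.
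- [JPP] W. Jo, J. Park, K. Park, *The algebraic Montgomery–Yang problem*, arXiv:2607.06686.
- [Ka] T. Kawasaki, *The index of elliptic operators over V-manifolds*, Nagoya Math. J. 84 (1981).
- [Ko] J. Kollár, *Is there a topological Bogomolov–Miyaoka–Yau inequality?*, arXiv:math/0602562.
- [KW] A. Kapustin, E. Witten, *Electric-magnetic duality and the geometric Langlands program*, Commun. Number Theory Phys. 1 (2007).
- [LP1] P. Lisca, A. Parma, *Horizontal decompositions, II*, arXiv:2302.14606.
- [LP2] P. Lisca, A. Parma, *On almost complex embeddings of rational homology balls*, arXiv:2011.01784.
- [MY] D. Montgomery, C. T. Yang, *Differentiable pseudo-free circle actions on homotopy seven spheres*, Lecture Notes in Math. 298 (1972).
- [NZ] W. Neumann, D. Zagier, *A note on an invariant of Fintushel and Stern*, Lecture Notes in Math. 1167 (1985).
- [Ow] B. Owens, *Smooth, nonsymplectic embeddings of rational balls in the complex projective plane*, arXiv:1906.05913.
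- [Ta] C. H. Taubes, *Compactness theorems for SL(2;C) generalizations of the 4-dimensional anti-self dual equations*, arXiv:1307.6447.
- [Wi] E. Witten, *Supersymmetry and Morse theory*, J. Differential Geom. 17 (1982).
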